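# Automating Sum-of-Squares is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that it is NP-hard to distinguish unsatisfiable 3-CNF formulas with polynomial-size resolution refutations from those whose Sum-of-Squares (SoS) refutations need exponentially many monomials. Hence SoS is not automatable unless P = NP. The same construction shows that SoS degree is EXPTIME-hard to approximate within a polynomial factor. The construction resembles the roads, turnpikes and block amplification that Chan, Lauria, Nordström and Vinyals introduced for pebble games.

## 1. Introduction

Each Boolean variable $z$ has a twin $\bar z=1-z$. A monomial is a product of variables and twins. For a clause $C$, let $\overline C$ be the monomial that equals 1 exactly when $C$ is false. An *SoS refutation* of a CNF $F$ consists of real polynomials $f_i$ and $q_C$ such that

$$-1=\sum_i f_i^2+\sum_{C\in F}q_C\,\overline C\qquad\text{on all Boolean assignments.}\tag{1}$$

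Its *size* is the number of monomials in the $f_i$ and $q_C$. Its *degree* is the largest degree of any $f_i^2$ or $q_C\overline C$. Our size lower bounds charge nothing for coefficients or Boolean axioms. Our upper bounds hold when both are written out.

A proof system is *automatable* [BPR00] if an algorithm refutes every unsatisfiable CNF in time polynomial in the size of the formula and of its shortest refutation.

### Previous work

Atserias and Müller [AM20] proved that automating resolution is NP-hard. This was extended to cutting planes [GKMP20], to $k$-DNF resolution [Gar20], and to Nullstellensatz, polynomial calculus and Sherali–Adams [dR+21]. See [ARKR26] for a recent account. The lower bounds in [dR+21] rest on pigeonhole principles, which are easy for SoS, and the case of SoS was left open.

To our knowledge, no hardness of automating SoS was known under any standard assumption. It was known that low-degree SoS proofs can need huge coefficients [OD17, RW17, Hak21]. That obstacle concerns a different question, namely finding degree-$d$ proofs in time $N^{O(d)}$, which we do not address.

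For measures related to degree, resolution width is EXPTIME-complete [Ber12], and so is Weisfeiler–Leman equivalence when the dimension is part of the input [OAI26]. These results concern exact values. Resolution depth is PSPACE-hard to approximate within any additive constant [CLNV].

### Results

**Theorem 1.** There are constants $c,\delta>0$ and a polynomial-time map from 3-CNFs $\varphi$ to unsatisfiable 3-CNFs $F_\varphi$ with the following properties, where $N$ is the size of $F_\varphi$.

- If $\varphi$ is satisfiable, then $F_\varphi$ has a resolution refutation and an SoS refutation of bit-length at most $N^c$.
- If $\varphi$ is unsatisfiable, then every SoS refutation of $F_\varphi$ has size at least $2^{N^\delta}$.

Consequently, if SoS is automatable in polynomial, quasipolynomial or subexponential time, then NP is contained in the corresponding deterministic time class. This holds whether proofs are measured in monomials or in bits. It also holds for every proof system that lies between resolution and SoS.

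**Theorem 2.** There is $\delta>0$ such that, for every $\varepsilon\in(0,\delta)$, it is EXPTIME-hard to distinguish the following two cases for an unsatisfiable 3-CNF of size $N$.

- It has a resolution refutation of width at most $N^\varepsilon$, and hence SoS degree $O(N^\varepsilon)$.
- Its SoS degree is at least $N^\delta$.

In particular, unconditionally, no polynomial-time algorithm approximates SoS degree within a factor $N^{\delta/2}$.

As a by-product, we extend the coefficient lower bound of Göös et al. [GHJ+22] from Sherali–Adams to SoS.

**Theorem 3.** There are $\delta>0$ and infinitely many 3-CNFs with the following properties, where $N$ denotes their size. They have constant-width resolution refutations of polynomial size. Every SoS refutation of degree at most $N^\delta$ has a coefficient of magnitude at least $2^{N^\delta}$.

### The idea and its sources

Following [AM20, dR+21], we start with a formula saying that a small table contains a defender's whole strategy in a game. Each entry holds a state and points to the entries holding the defender's replies. SoS can refute such a formula by following pointers and counting states, whoever wins the game.

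Our way of preventing this resembles three devices of Chan, Lauria, Nordström and Vinyals [CLNV]:

- They widen a path into a *road*, which a player with a small budget cannot cut.
- They connect gadgets through *turnpikes*, which charge a toll for each passage.
- They amplify a constant gap by substituting a block for each vertex of an outer graph, and analyse the result by projection.

We replace each pointer by a turnpike, obtained by substituting a road for each vertex of a long path. Resolution crosses it at polynomial cost. Low-degree SoS loses a factor 2 of probability on each road, and we prove this by projecting one road at a time. So SoS learns only that a reply is in the table with exponentially small probability, which is consistent with the table being small. We use the terminology of [CLNV] but none of its theorems.

Repeatedly merging random paths also drives the Sherali–Adams bound of [GHJ+22]. Extrapolating a count to an impossible value goes back to Grigoriev [Gri01], and we use Markov's inequality as in [NS94]. The selector lifting is of the kind used in [dR+21]. The new steps are positivity on squares (Lemma 7) and the composition argument (Proposition 8).

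## 2. The construction

### Games

A *game* consists of a start state $x^0\in\{0,1\}^n$ and CNFs $\Gamma_1,\dots,\Gamma_b$ in $2n$ variables $(x,x')$. In state $x$, Challenger picks a move $\beta\in[b]$. Defender must then pick a *reply*, that is, a state $x'$ with $\Gamma_\beta(x,x')$ true, and play continues from $x'$. Challenger wins if Defender has no reply.

A set $\mathcal S\ni x^0$ is *safe* if every $x\in\mathcal S$ has a reply in $\mathcal S$ to every move. Either Challenger can force a win or a safe set exists.

The game is *deterministic* if for all $x,\beta$ there is a state $x^\beta$ with the following property: for each $i$, the values $x$ and $x'_i=1-x^\beta_i$ already falsify a clause of $\Gamma_\beta$.

**Theorem 4.** Given a game and an integer $K\ge3$ that is at least $n$, $b$ and the total size of the $\Gamma_\beta$, one can construct in time $K^{O(1)}$ a 3-CNF $F$ of size at least $K$ such that:

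- **(a)** If Challenger wins, then $F$ has a resolution refutation of width $O(n)$. If the game is deterministic and he wins in $s$ moves, then $F$ has one of size $sK^{O(1)}$.
- **(b)** If a safe set exists, then every SoS refutation of $F$ has size at least $(4/3)^{(K-2)/3}$ and degree greater than $(K-3)/3$.
- **(c)** $F$ is unsatisfiable unless some safe set has at most $3K+3$ states.

All implied constants are absolute. We fix

$$L=2K+1,\qquad M=96(2K)^4,\qquad R=3K+3,\qquad J=Rb,$$
$$Y=(2^n+1)^R(R+1)^J,\qquad T=\lceil\log_2(3^J\,36^R\,Y)\rceil .$$

All of these except $Y$ are polynomial in $K$.

### The formula $G$

There are $R$ *slots*. Slot $u\in[R]$ has a variable $a_u$, meaning that it is active, and $n$ variables $x_u$ holding a state.

For each pair $(u,\beta)$ there is a *turnpike*, so there are $J$ turnpikes. A turnpike consists of a *root* node followed by $T$ *roads*. Each road has $L$ layers of $M$ nodes. We regard the root as the last layer of road 0. The nodes in the last layer of road $T$ are the *exits*.

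The *targets* of an exit are the $R$ slots. The targets of any other node are the $M$ nodes of the next layer.

A node $w$ with $k$ targets has variables $e_{w,0},\dots,e_{w,k}$ and $p_{w,1},\dots,p_{w,k}$. Here $e_{w,0}$ means that $w$ is active, and $p_{w,j}$ means that $w$ points to its $j$-th target. The clauses of $G$ are as follows, with tautologies omitted.

- **(G1)** For every node $w$: the clauses $\neg e_{w,j-1}\vee p_{w,j}\vee e_{w,j}$ for $j\in[k]$, and $\neg e_{w,k}$.
- **(G2)** If $w$ is not an exit and $w'$ is its $j$-th target: $\neg p_{w,j}\vee e_{w',0}$.
- **(G3)** Unit clauses stating $a_1=1$ and $x_1=x^0$.
- **(G4)** If $\rho$ is the root of turnpike $(u,\beta)$: $\neg a_u\vee e_{\rho,0}$.
- **(G5)** For every exit $w$ of turnpike $(u,\beta)$ and every $v\in[R]$: the clause $\neg p_{w,v}\vee a_v$, and $\neg p_{w,v}\vee C(x_u,x_v)$ for all $C\in\Gamma_\beta$.

The variables of one slot or one node form a *block*. Every clause meets at most three blocks.

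### The formula $F$

Give each block $B$ a *selector* variable $\sigma_B$, and give each variable $z$ of $G$ two copies $z^0,z^1$.

Let $C=\ell_1\vee\dots\vee\ell_k$ be a clause of $G$ meeting the blocks $B_1,\dots,B_r$, and let $c\in\{0,1\}^r$. Write $\ell_j^c$ for $\ell_j$ in the copy that $c$ specifies for its block. Write $\nu_i$ for the literal "$\sigma_{B_i}\ne c_i$", omitted when $i>r$. For each pair $(C,c)$, take fresh variables $d,d',y_0,\dots,y_k$ and put these clauses into $F$:

$$\neg d\vee\nu_1\vee d',\qquad \neg d'\vee\nu_2\vee\nu_3,$$
$$d\vee y_0,\qquad \neg y_{j-1}\vee\ell_j^c\vee y_j\ \ (j\in[k]),\qquad \neg y_k\vee d.\tag{2}$$

They imply that if the selectors equal $c$, then copy $c$ of $C$ is true.

**Proof of Theorem 4(c).** In a satisfying assignment of $F$, the selected copies satisfy $G$. Following pointers from the root of turnpike $(u,\beta)$, for an active slot $u$, leads to an active slot that holds a reply. So the states in the active slots form a safe set of size at most $R$. ∎

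## 3. Short refutations

We use the standard game view of resolution [Pud00]. A refutation is a DAG of partial assignments, called *records*, starting from the empty record. Every non-sink either queries a variable or forgets some values. Every sink falsifies a clause. Up to constant factors, size is the number of records and width is the length of the longest record.

**Proof of Theorem 4(a).** The *rank* of a state is the least number of moves in which Challenger can force a win from it. Fix an optimal move for each state of finite rank.

We first refute $G$, stopping whenever a clause is falsified. Querying slot 1 gives the record $a_1=1$, $x_1=x^0$. From a record $a_u=1$, $x_u=x$, where the optimal move is $\beta$, proceed as follows.

1. Query $e_{\rho,0}$ at the root of turnpike $(u,\beta)$. By (G4) it equals 1.
2. At an active node $w$, query $p_{w,1},e_{w,1},p_{w,2},\dots$, keeping only the latest values. By (G1) we find some $p_{w,j}=1$.
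3. If $w$ is not an exit, query whether its target is active. By (G2) it is. Forget $w$ and repeat step 2 at the target.
4. If $w$ is an exit pointing to $v$, query $a_v$ and then the bits of $x_v$ one at a time. By (G5), $a_v=1$ and $x_v$ is a reply. Forget everything except slot $v$.

The reply has smaller rank, so the process is acyclic. Each record has at most $2n+O(1)$ variables from at most three blocks.

In a deterministic game, step 4 stops at the first bit that differs from $x^\beta$. Only $s$ states then occur, so there are $sK^{O(1)}$ records.

To refute $F$, query a block's selector before using the block, remember it while the block is in the record, and use the selected copy. This multiplies the number of records by a constant. When a clause of $G$ is falsified, query $d',d,y_0,\dots,y_k$ in this order, keeping $d$ and the latest $y_j$. This falsifies a clause of (2). ∎

The following simulation is standard [DMR09, ALN16].

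**Lemma 5.** A resolution refutation of size $S$ and width $w$ yields an SoS refutation of degree $O(w)$ whose bit-length is polynomial in $S$ and the size of the formula.

*Proof.* Identify a record with the monomial that tests it. At a query, the record is the sum of its two children. At a forgetting step, it equals its child minus a sum of $O(w)$ monomials. At a sink, it is a multiple of some $\overline C$.

Add these identities, weighting each record by the number of paths that reach it. The weights have $O(S)$ bits. The result expresses $-1$ as a nonnegative integer combination of monomials, minus multiples of the $\overline C$. Every monomial equals its own square on Boolean inputs, and every weight is a sum of $O(S)$ integer squares. ∎

## 4. The toll of a turnpike

From now on, a node with $k$ targets takes a *value* in $\{0,\dots,k\}$, where 0 means inactive. Its variables are the indicator functions $p_{w,j}=[w=j]$ and $e_{w,j}=[w>j]$, so (G1) always holds. A slot takes a value in $\{0,1\}^{1+n}$. Let $\Omega$ be the set of assignments of values to all blocks.

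A function has *block degree* at most $d$ if it is a sum of functions that each depend on at most $d$ blocks. For a signed measure $\Phi$, we write $\Phi(f)$ for the integral of $f$.

**Lemma 6.** Let $d\ge1$ and $M=96d^4$. If a real polynomial $\pi$ of degree at most $d$ is nonnegative at $1,\dots,M$, then

$$\pi(0)\ge-\frac16\cdot\frac1M\sum_{m=1}^M\pi(m).$$

*Proof.* Let $H=\max_{[0,M]}|\pi|$. Markov's inequality for polynomials gives $|\pi'|\le 2d^2H/M$ on $[0,M]$. Since $\pi(1)\ge0$, we get $\pi(0)\ge-2d^2H/M$.

Also, $|\pi|\ge H/2$ on some subinterval of $[0,M]$ of length $M/(4d^2)$. This length is an integer, so the subinterval contains at least that many elements of $[M]$. The average of $\pi$ over $[M]$ is therefore at least $H/(8d^2)$. Thus $\pi(0)$ is at least $-16d^4/M=-1/6$ times the average. ∎

In the rest of this section we consider a single turnpike. Let $V$ be the space of functions of its nodes that have block degree at most $K$. The next lemma holds for every $T\ge1$.

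**Lemma 7 (Turnpike lemma).** There are probability distributions $\Phi^v$ for $v\in[R]$, a signed measure $\Phi^*$, positive semidefinite quadratic forms $P,Q$ on $V$, and a number $0<\epsilon\le2^{-T}$ such that:

- **(i)** On the support of $\Phi^v$, the root is active, (G2) holds, and all active exits point to $v$.
- **(ii)** $\Phi^*(1)>0$, and the root is active on the support of $\Phi^*$. Moreover, $\Phi^*(hf)=0$ whenever $h$ has block degree at most $2K-2$ and $f$ is either $\overline C$ for a clause $C$ in (G2) or $p_{w,v}$ for an exit $w$.
- **(iii)** For all $g\in V$ and $v\in[R]$,
$$\Phi^*(g^2)=P(g)-2\epsilon Q(g),\qquad \epsilon Q(g)\le P(g),\qquad Q(g)\le\Phi^v(g^2).$$
Also $P(1)=1$.

In words, $\Phi^*$ pretends that the root is active while no exit is, and it fails to be nonnegative on squares only by an exponentially small amount.

*Proof.* **Step 1: a random process.** Choose $m_1,\dots,m_T\in[M]$ independently and uniformly. Make the root active. For $i=1,\dots,T$, do the following.

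- Choose a uniformly random *entrance* in the first layer of road $i$. Point all active nodes in the last layer of road $i-1$ to it.
- Activate the entrance and a uniformly random set of $m_i-1$ other nodes of that layer.
- For $t=1,\dots,L-1$, point the active nodes of layer $t$ into layer $t+1$ by a uniformly random injection. Its image is the set of active nodes of layer $t+1$.

The symbol $\mathbb E$ refers to this process. Pointing all active exits to $v$ gives $\Phi^v$, and (i) holds.

The *$i$-th prefix* consists of the values of all nodes before the last layer of road $i$, together with the set of active nodes in that layer. An *$i$-monomial* is a product of factors on distinct nodes. The allowed factors are $[w=j]$ with $j\neq0$ for $w$ before that layer, and $[w\ne0]$ for $w$ in it.

The $i$-monomials with at most $d$ factors form a basis of the functions of block degree at most $d$ that depend only on the $i$-th prefix. Let $V_i\subseteq V$ be this space for $d=K$.

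For any function $f$, let $f|_i$ be obtained by setting to 0 every node in or after the last layer of road $i$.

**Step 2: expectations are polynomials in $m_i$.** Let $f$ be an $i$-monomial with $k\le2K$ factors, all in road $i$, and let $w$ be a node in the first layer of road $i$. Consider

$$\mathbb E[f\mid m_i=m]\qquad\text{and}\qquad \mathbb E\big[f\cdot[\text{entrance}=w]\ \big|\ m_i=m\big].$$

We claim three things.

- **(A)** For $m\in[M]$, both are given by polynomials in $m$ of degree at most $k$.
- **(B)** The first polynomial vanishes at 0 if $k\ge1$.
- **(C)** Both polynomials vanish at 0 if $f$ has a factor in layer $L$.

If $f$ prescribes the same target for two nodes, both expectations are 0. Otherwise let $S_t$ be the set of nodes of layer $t$ that occur in $f$, and let $U_{t+1}$ be the set of their prescribed targets. Put $U_1=\emptyset$ for the first expectation and $U_1=\{w\}$ for the second. With $(a)_r=a(a-1)\cdots(a-r+1)$, the expectation equals

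$$\prod_{t=1}^{L}\frac{(m-|U_t|)_{|S_t\setminus U_t|}}{(M)_{|S_t\cup U_t|}}.\tag{3}$$

To see this, expose the layers in order. Given the earlier requirements, the prescribed pointers into layer $t$ are correct with probability $1/(M)_{|U_t|}$. The other $m-|U_t|$ active nodes of that layer then form a uniformly random subset of the remaining nodes. This subset must contain $S_t\setminus U_t$. Together these give the $t$-th factor. If the earlier requirements are impossible, an earlier factor is already 0.

Formula (3) proves (A). It vanishes at $m=0$ whenever $U_t=\emptyset\ne S_t$ for some $t$. For (B), take the first nonempty $S_t$. For (C), some $S_t$ is empty because $k<L$, while $S_L$ is not. So $S_{t-1}=\emptyset\neq S_t$ for some $t\ge2$, and then $U_t=\emptyset$.

**Step 3: extrapolating to an empty road.** By Lagrange interpolation, choose $\lambda_1,\dots,\lambda_{2K+1}$ with $\sum_m\lambda_m\pi(m)=\pi(0)$ for all polynomials $\pi$ of degree at most $2K$.

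Let $\mu_{i,m}$ be the following distribution. Generate the $i$-th prefix conditioned on $m_i=m$. Point the active nodes in the last layer of road $i$ to their first target, and set all later nodes to 0. Define

$$D_i=\sum_{m=1}^{2K+1}\lambda_m\,\mu_{i,m}.$$

Then $D_i(1)=1$.

Next we define a projection $\Pi_i$ that removes road $i$. Write an $i$-monomial with at most $2K$ factors as $f=f_0f_1f_2$. Here $f_2$ contains the factors in road $i$, $f_1$ those in the last layer of road $i-1$, and $f_0$ the earlier ones. Let $f_1^\circ$ be $f_1$ with each $[w=j]$ replaced by $[w\ne0]$. For every $(i-1)$-th prefix $\omega$ that the process can generate,

$$\mathbb E[f\mid\omega,\ m_i=m]=f_0(\omega)\,f_1^\circ(\omega)\,\pi_f(m).$$

If $f_1=1$, then $\pi_f$ is the first polynomial of Step 2, applied to $f_2$. If $f_1\neq1$ and its factors all name the same target, then $\pi_f$ is the second. Otherwise $\pi_f=0$.

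Set $\Pi_if=\pi_f(0)f_0f_1^\circ$ and extend linearly. For every function $f$ of the $i$-th prefix with block degree at most $2K$,

$$(\Pi_if)(\omega)=\sum_m\lambda_m\,\mathbb E[f\mid\omega,\ m_i=m],\qquad D_i(f)=\mathbb E[\Pi_if].\tag{4}$$

We need two further properties. The first is

$$\Pi_iV_i\subseteq V_{i-1}\qquad\text{and}\qquad(\Pi_if)|_{i-1}=f|_{i-1}\quad\text{for }f\in V_i.\tag{5}$$

The inclusion is clear. Check the identity on monomials. If $f_1=f_2=1$, both sides equal $f_0$. If $f_1\ne1$, both sides are 0. If $f_1=1$ and $f_2\ne1$, both sides are 0 by (B).

The second is

$$D_i(f)=D_i(f|_i)\qquad\text{for every }f\text{ of block degree at most }2K.\tag{6}$$

Expand $f$ in products of indicators $[w=j]$ with $j\ne0$. Then $f-f|_i$ is a combination of products with a factor in or after the last layer of road $i$. On the support of $D_i$, such a product agrees either with 0 or with an $i$-monomial that has a factor in that layer. By (C), $\Pi_i$ sends this monomial to 0. Now apply (4).

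**Step 4: each road costs a factor 2.** Let $g\in V$, and let $h\in V_T$ satisfy $h|_T=g|_T$. Define

$$g_T=h,\qquad g_{i-1}=\Pi_ig_i,\qquad X_i=\mathbb E[g_i^2]\ge0.$$

By (5) and downward induction, $g_i\in V_i$ and $g_i|_i=g|_i$. Hence (6) gives $D_i(g^2)=D_i(g_i^2)$.

Since $g_{i-1}$ depends only on the $(i-1)$-th prefix, (4) gives

$$D_i(g_ig_{i-1})=\mathbb E[g_{i-1}\,\Pi_ig_i]=X_{i-1}=D_i(g_{i-1}^2).$$

Therefore

$$D_i(g^2)=X_{i-1}+D_i\big((g_i-g_{i-1})^2\big).$$

The last term is the value at 0 of the polynomial $m\mapsto\mathbb E[(g_i-g_{i-1})^2\mid m_i=m]$. This polynomial has degree at most $2K$ and is nonnegative on $[M]$. Its average over $[M]$ is at most $2X_i+2X_{i-1}$. Lemma 6 yields

$$D_i(g^2)\ \ge\ X_{i-1}-\tfrac13(X_i+X_{i-1})\ =\ \tfrac13(2X_{i-1}-X_i).$$

Put $\Psi=\sum_{i=1}^T2^{-i}D_i$. The sum telescopes:

$$\Psi(g^2)\ \ge\ \tfrac13\big(X_0-2^{-T}X_T\big)\ \ge\ -\tfrac13\,2^{-T}\,\mathbb E[h^2].\tag{7}$$

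**Step 5: conclusion.** Define

$$Q(g)=\min\{\mathbb E[h^2]:h\in V_T,\ h|_T=g|_T\}.$$

This is the squared $L^2$ distance from $g|_T$ to the subspace $\{h\in V_T:h|_T=0\}$. So $Q$ is a positive semidefinite quadratic form. Taking $h$ to be $g$ with the value of every active exit replaced by $v$ shows that $Q(g)\le\Phi^v(g^2)$.

Let $\epsilon_0=2^{-T}/3$ and $\kappa=\Psi(1)+2\epsilon_0Q(1)\ge1/2$. Set

$$\Phi^*=\Psi/\kappa,\qquad\epsilon=\epsilon_0/\kappa,\qquad P(g)=\Phi^*(g^2)+2\epsilon Q(g).$$

Then $\epsilon\le2^{-T}$ and $P(1)=1$. Inequality (7) gives $P\ge\epsilon Q$. This proves (iii).

For (ii), the first two assertions are clear. For the third, it suffices to show $D_i(hf)=0$ for each $i$. The function $f$ has a factor $p_{w,j}$. If $w$ lies in or after the last layer of road $i$, then $(hf)|_i=0$ and (6) applies. Otherwise $f=\overline C$ for a clause $C$ of (G2) that holds throughout the support of $D_i$. ∎

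## 5. Composing the turnpikes

**Proposition 8.** If the game has a safe set $\mathcal S$, then there is a signed measure $\Lambda$ on $\Omega$ such that:

1. $\Lambda(1)>0$.
2. $\Lambda(h\overline C)=0$ for all $C\in G$ and all $h$ of block degree at most $2K-3$.
3. $\Lambda(g^2)\ge0$ for all $g$ of block degree at most $K$.

*Proof.* A *table* $\gamma$ consists of:

- a set $A\subseteq[R]$ of active slots, with $1\in A$;
- states $x_u\in\mathcal S$ for $u\in A$, with $x_1=x^0$;
- a partial map $r:A\times[b]\to A$ such that $x_{r(u,\beta)}$ is a reply to $\beta$ at $x_u$ whenever $r(u,\beta)$ is defined.

There is at least one table, and there are at most $Y$.

In a table, each turnpike $(u,\beta)$ has a *status*. It is *closed* if $u\notin A$, *routed to $v$* if $r(u,\beta)=v$, and *dangling* otherwise.

Define a product measure $\Lambda_\gamma$ as follows. Slot $u$ has the value $(1,x_u)$ if $u\in A$, and is all zero otherwise. A closed turnpike is all zero. A turnpike routed to $v$ has measure $\Phi^v$. A dangling turnpike has measure $\Phi^*$. Let

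$$\Lambda=\sum_\gamma\Lambda_\gamma .$$

Each $\Lambda_\gamma$ has positive total mass, which proves part 1.

For part 2, clauses (G1), (G3) and (G4) hold on the support of every $\Lambda_\gamma$. A clause in (G2) or (G5) involves a single turnpike. If that turnpike is closed or routed, the clause holds on the support. If it is dangling, fix all blocks outside it and apply Lemma 7(ii).

**Reducing part 3 to one turnpike.** Fix $g$ of block degree at most $K$. Giving the slots their values in $\gamma$ turns $g$ into an element $g_\gamma\in V^{\otimes J}$.

For a turnpike $\tau$, let $P_{\gamma,\tau}=P$ if $\tau$ is dangling in $\gamma$. Otherwise let $P_{\gamma,\tau}(f)$ be the expectation of $f^2$ under the distribution of $\tau$. All these forms are positive semidefinite and take the value 1 on the constant function 1. Put

$$S(\gamma)=\Big(\bigotimes_\tau P_{\gamma,\tau}\Big)(g_\gamma)\ge0,\qquad S_{\max}=\max_\gamma S(\gamma).$$

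For dangling $\tau$, define $S_\tau(\gamma)$ in the same way, but with $Q$ in place of $P$ at $\tau$.

The value $\Lambda_\gamma(g^2)$ is obtained from $S(\gamma)$ by using $P-2\epsilon Q$ at every dangling turnpike. Expand this tensor product. Besides $S(\gamma)$, there is one term for each nonempty set $I$ of dangling turnpikes.

Tensoring with a positive semidefinite form preserves inequalities between forms. Since $\epsilon Q\le P$, the term for $I$ has absolute value at most $2^{|I|}\epsilon S_\tau(\gamma)$ for any $\tau\in I$. Summing over $I$ gives

$$\Lambda_\gamma(g^2)\ \ge\ S(\gamma)-3^J\epsilon\max_\tau S_\tau(\gamma),\tag{8}$$

where a maximum over no turnpikes is 0.

**Claim.** If $\tau$ is dangling in $\gamma$, then $S_\tau(\gamma)\le36^R S_{\max}$.

Given the claim, summing (8) over all tables gives

$$\Lambda(g^2)\ge S_{\max}\,\big(1-Y\,3^J\,36^R\,2^{-T}\big)\ge0,$$

by the choice of $T$. It remains to prove the claim.

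**Proof of the claim.** Let $\tau=(u,\beta)$. For each form $B$ that occurs as some $P_{\eta,\tau'}$, choose a linear map $\iota_B:V\to\mathbb R^{\dim V}$ with $\|\iota_Bf\|^2=B(f)$. Since $B(1)=1$, we can compose these maps with orthogonal transformations so that $\iota_B1$ is the same unit vector for every $B$. Choose also $\iota_Q$ with $\|\iota_Qf\|^2=Q(f)$.

For any table $\eta$, define the vector

$$H(\eta)=\Big(\iota_Q\otimes\bigotimes_{\tau'\ne\tau}\iota_{P_{\eta,\tau'}}\Big)\,g_\eta ,$$

where $\iota_Q$ acts on the factor of $\tau$. Then $\|H(\gamma)\|^2=S_\tau(\gamma)$. Because $Q(f)\le\Phi^v(f^2)$ for every $v$, we also have

$$\|H(\eta)\|^2\le S(\eta)\le S_{\max}\qquad\text{if $\tau$ is routed in $\eta$.}\tag{9}$$

Write $g$ as a sum of products of single-block functions, each product involving at most $K$ blocks. A turnpike $\tau'\neq\tau$ that a product does not involve contributes the same vector $\iota_B1$, whatever its status. The map applied at $\tau$ never changes. Hence:

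> $(*)$ $H$ is a sum of functions that each depend on at most $K$ items. An item is the value of a slot or the status of a turnpike other than $\tau$.

We use the following elementary fact. Suppose a vector-valued function $\phi$ on the subsets of a finite set is a sum of functions that each depend on the membership of at most $d$ elements. Then its Möbius coefficient $\sum_{Z'\subseteq Z}(-1)^{|Z\setminus Z'|}\phi(Z')$ vanishes whenever $|Z|>d$.

*First we make room in the table.* For $Z\subseteq A\setminus\{1,u\}$, let $\gamma_Z$ be the table that keeps only the active slots $Z\cup\{1,u\}$. Routes to deleted slots become undefined.

The value of a slot depends on one membership in $Z$, and the status of a turnpike depends on at most two. By $(*)$, the fact applies to $Z\mapsto H(\gamma_Z)$ with $d=2K$. Möbius inversion therefore writes $H(\gamma)$ as a signed sum of at most $3^R$ vectors $H(\gamma_{Z'})$ with $|Z'|\le2K$.

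So there is a table $\eta$ with at most $2K+2$ active slots, in which $\tau$ is still dangling, such that

$$\|H(\gamma)\|\le3^R\,\|H(\eta)\|.$$

*Then we route $\tau$.* Since $R=3K+3$, the table $\eta$ has a set $I$ of $K+1$ inactive slots. Since $\mathcal S$ is safe, there is a reply $x'\in\mathcal S$ to $\beta$ at $x_u$.

For $Z\subseteq I$, form the table $\eta^Z$ by activating the slots in $Z$ with state $x'$, leaving their turnpikes dangling. If $Z\ne\emptyset$, also route $\tau$ to $\min Z$.

Every item in $(*)$ now depends on at most one membership in $Z$, because the status of $\tau$ is not an item. The fact with $d=K$ gives

$$\sum_{Z\subseteq I}(-1)^{|Z|}H(\eta^Z)=0.$$

Here $\eta^\emptyset=\eta$, and (9) applies to every other term. Thus $\|H(\eta)\|\le2^{K+1}\sqrt{S_{\max}}$.

Combining the two bounds gives $S_\tau(\gamma)\le(3^R2^{K+1})^2S_{\max}\le36^RS_{\max}$. ∎

## 6. From block degree to size

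**Proof of Theorem 4(b).** We define a random substitution $\theta$ that replaces each variable of $F$ by a Boolean function on $\Omega$.

- Set the selectors independently and uniformly.
- For a variable $z$ in block $B$, replace the selected copy $z^{\sigma_B}$ by the function $z$. Set the other copy to a fresh random bit.
- For each pair $(C,c)$, set $d=\nu_1\vee\nu_2\vee\nu_3$ and $d'=\nu_2\vee\nu_3$.
- If $d=1$, set all of $y_0,\dots,y_k$ to one common fresh random bit. If $d=0$, replace $y_j$ by the indicator that $\ell_1,\dots,\ell_j$ are all false, so that $y_0=1$.

Every clause in (2) becomes identically true, with one exception. When $d=0$, the clause $\neg y_k\vee d$ becomes equivalent to $C$.

Define the *support* of a copy $z^0$ or $z^1$ to be the block of $z$. The support of $y_j$ is the set of blocks met by $C$. All other variables have empty support. The support of a monomial is the union of the supports of its variables. After the substitution, a monomial depends only on the blocks in its support.

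Consider a monomial whose support has at least $K-2$ blocks. Supports of variables have at most three blocks. So we can greedily choose at least $(K-2)/3$ of its literals, each with a block in its support that lies outside the supports of the earlier choices.

Take these literals in order, and condition on the selectors and random bits relevant to the earlier ones. With probability $1/2$, the selector of the new block disagrees with the copy to which the current literal belongs. In that case its variable is set to a fresh random bit, which makes the literal 0 with probability $1/2$. So the monomial survives with probability at most $(3/4)^{(K-2)/3}$.

Suppose a refutation (1) of $F$ has size less than $(4/3)^{(K-2)/3}$. By a union bound, some $\theta$ kills all its monomials with support of size at least $K-2$. If instead the refutation has degree at most $(K-3)/3$, it has no such monomials, and we take any $\theta$.

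In both cases we obtain an identity on $\Omega$,

$$-1=\sum_i g_i^2+\sum_{C\in G}h_C\,\overline C ,$$

in which all $g_i$ and $h_C$ have block degree at most $K-3$. Applying $\Lambda$ from Proposition 8 gives $-\Lambda(1)\ge0$, a contradiction. ∎

**Other conventions.** Theorem 1 also holds under the two usual variations of the definition.

*Clauses as inequalities.* Suppose a clause $D$ is encoded as $\sum_{\ell\in D}\ell-1\ge0$. On Boolean inputs the left side equals $r_D^2-\overline D$ for some function $r_D$ of the variables of $D$. After the substitution, $r_D$ depends on at most three blocks. Hence $\Lambda$ is nonnegative on $g^2(r_D^2-\overline D)$ for every $g$ of block degree at most $K-3$, and the lower bound holds. The upper bound holds because $-m=m^2(\sum_{\ell\in D}\ell-1)$ for every monomial $m$ that falsifies $D$.

*No twin variables.* For each variable $z$ of $F$, add a variable $z'$ and the clauses $z\vee z'$ and $\neg z\vee\neg z'$. Their polynomials differ by $1-z-z'$, so $z'$ serves as a twin in the upper bound. Substituting $z'=\bar z$ preserves the lower bound.

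## 7. Proofs of the main theorems

**Proof of Theorem 1.** Let $\varphi$ have variables $z_1,\dots,z_k$. A state has a bit $t_i$ for each variable, meaning that it has been set, and a bit $c_j$ for each clause, meaning that it has been satisfied. The start state is all zero. There are two kinds of moves.

- Move $(i,\alpha)$, for $\alpha\in\{0,1\}$, changes nothing if $t_i=1$. Otherwise it sets $t_i=1$, and sets $c_j=1$ for every clause satisfied by $z_i=\alpha$.
- Move *stop* changes nothing, but its CNF also contains the clause $\bigvee_j\neg c_j$.

Each new bit is a function of at most two old bits. Writing these functions as clauses gives a deterministic game of polynomial size.

If $\varphi$ is satisfiable, Challenger plays a satisfying assignment and then *stop*, winning in $k+1$ moves. If $\varphi$ is unsatisfiable, every reachable state has some $c_j=0$, so the reachable states form a safe set.

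Every safe set has at least $2^k$ states, since Challenger can force any value of $(t_1,\dots,t_k)$. Let $K$ be the size of the game. By first padding $\varphi$ with dummy variables, we may assume that $K$ is large and that $2^k>3K+3$.

Let $F_\varphi$ be the formula of Theorem 4. It is unsatisfiable by part (c), and its size satisfies $K\le N\le K^{O(1)}$. Part (a) with Lemma 5 gives the upper bound, and part (b) gives the lower bound.

Finally, suppose an algorithm automates SoS. Run it on $F_\varphi$ for the time it is allowed when a refutation of size $N^c$ exists. If $\varphi$ is satisfiable, it halts. If not, it cannot halt, because its output would need $2^{N^\delta}$ monomials. This decides 3-SAT within the stated time bounds. ∎

**Proof of Theorem 2.** Every language in EXPTIME is decided by an alternating polynomial-space machine [CKS81]. We may assume that existential and universal steps alternate, starting with an existential step, that each step has two options, and that halting configurations repeat forever.

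A state of the game consists of a configuration and auxiliary bits. Challenger's move is an existential option. A reply is allowed if the current configuration is not accepting and the new one results from that option followed by some universal option. A polynomial-size circuit checks this condition. Storing its gate values in the auxiliary bits of the reply expresses the condition as a CNF. Challenger wins exactly when the machine accepts.

Double the number of state bits by adding dummy bits. The existing moves leave them unchanged, and each has a new move that flips it and changes nothing else. This preserves the winner and makes every safe set exponentially large.

Let $k_0$ be the size of the game, which we may assume is large, and apply Theorem 4 with $K=k_0^{\lceil2/\varepsilon\rceil}$. The formula is unsatisfiable by part (c). If the machine accepts, the width is $O(k_0)\le N^\varepsilon$. Otherwise the SoS degree exceeds $(K-3)/3\ge N^\delta$. The constant $\delta$ is absolute because $N\le K^{O(1)}$ with an absolute exponent.

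The unconditional statement follows from the time hierarchy theorem. ∎

**Proof of Theorem 3.** Take one turnpike with $T=K^2$. Use the clauses (G1) and (G2), the unit clause saying that the root is active, and the unit clauses $\neg p_{w,v}$ for all exits $w$. This 3-CNF has size $N=K^{O(1)}$. Following pointers as in Section 3 refutes it in constant width and polynomial size.

By Lemma 7(iii), the measure $\Phi^*+\epsilon\Phi^1$ is nonnegative on squares of functions in $V$ and has total mass at least $1/2$. Apply it to a refutation (1) of degree at most $2K-2$. By parts (i) and (ii), the only axiom terms that survive are those of the exit clauses, and they contribute only through $\epsilon\Phi^1$.

The coefficients of their multipliers therefore have total magnitude at least $1/(2\epsilon)\ge2^{K^2-1}$. There are only $N^{O(K)}$ such coefficients, so one has magnitude $2^{\Omega(K^2)}$. ∎
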